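\documentclass[10pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm, amssymb, amsmath, hyperref, enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title[Existence of $(2,3,5)$ Distributions on Closed Manifolds]{Osculating Flags, Contact Structures, and the Existence of $(2,3,5)$ Distributions on Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the existence of rank $2$ distributions with small growth vector $(2,3,5)$ on closed $5$-manifolds by reversing the symplectification procedure. We show that a Legendrian vector field on a contact $5$-manifold determines such a distribution whenever its osculating flag is complete, and we construct vector fields with this property in every formal homotopy class. Our main results are: (a) on a closed orientable $5$-manifold, every formal $(2,3,5)$ structure is homotopic to a genuine one, which settles the existence problem of Dave and Haller; (b) every closed parallelizable $5$-manifold carries a rank $2$ distribution of maximal growth, which answers a question of Kazarian and Shapiro in this rank and dimension.
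\end{abstract}
\maketitle

\section{Introduction}

In their 2019 paper \cite{DH}, S. Dave and S. Haller asked which orientable $5$-manifolds $M$ carry a rank $2$ distribution $D$ with small growth vector $(2,3,5)$, and which plane bundles occur as $D$. The Lie bracket imposes the condition $TM\cong D\oplus\R\oplus D$. On open manifolds this condition is sufficient, by M. Gromov's $h$-principle \cite{Gromov}. On closed manifolds, Dave and Haller determined when it holds and gave examples, but left open whether there are further obstructions.

The problem includes a case of an older question of M. Kazarian and B. Shapiro (see \cite{MA}): does every parallelizable manifold carry a distribution of maximal growth of any given rank? J. Mart\'inez-Aguirre \cite{MA} answered this affirmatively in rank at least $3$ by convex integration, and showed that in rank $2$ the differential relation is not ample. A further recent $h$-principle, for distributions of corank $2$ and odd rank, is given in \cite{JZ}. In rank $2$, existence is known in dimension $3$ \cite{Martinet} and in dimension $4$ \cite{Vogel, CPPP}. To our knowledge, dimension $5$ has remained open. We prove the following.

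\begin{theorem}\label{main}
Let $E$ be an oriented Euclidean plane bundle over a closed $5$-manifold $M$. Every formal $(2,3,5)$ structure\footnote{Formal and holonomic structures are defined in section \ref{sectionFormal}.} $\Phi:E\oplus\R\oplus E\to TM$ is homotopic to a holonomic one.
\end{theorem}

\begin{corollary}\label{cor}
Let $M$ be a closed connected orientable $5$-manifold.
\begin{enumerate}
\item A plane bundle $E$ is isomorphic to a $(2,3,5)$ distribution on $M$ if and only if it is orientable and $TM\cong E\oplus\R\oplus E$.
\item If $M$ is parallelizable, then $M$ carries a $(2,3,5)$ distribution.
\end{enumerate}
\end{corollary}

By \cite{DH}, for orientable $E$ the isomorphism in (1) exists exactly when $M$ is spin, $e(E)^2=\frac12p_1(M)$, and the Kervaire semicharacteristic $b_0+b_2+b_4 \bmod 2$ of $M$ vanishes. These three conditions are therefore the only obstructions.

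Our starting point is the symplectification procedure of B. Doubrov and I. Zelenko \cite{DZ}, in the form given by N. Day, Doubrov, and Zelenko \cite{DDZ}. There a rank $2$ distribution is extracted from an even contact structure by osculating along a line field and taking skew-orthogonal complements. Once the resulting flag is complete, the Tanaka symbol of that distribution is forced. We use this mechanism to produce distributions rather than to study given ones. The even contact structure is replaced by a contact structure on $M$ itself, and the characteristic line field by a Legendrian vector field $X$. We call $X$ \emph{convex} if its flag is complete. We will
\begin{enumerate}
\item show that a convex Legendrian vector field determines a $(2,3,5)$ distribution, and that a rapid helix around a Legendrian field is convex wherever its phase increases along the flow;
\item deform the helix, through periodic convex fields, into one whose phase decreases at an arbitrarily large rate;
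\item deduce an existence theorem for convex Legendrian fields on an arbitrary compact contact $5$-manifold;
\item combine this with the theorem of M. S. Borman, Y. Eliashberg, and E. Murphy \cite{BEM} and with a model near the Euler class of $E$.
\end{enumerate}
These steps are carried out in sections \ref{sectionOsculating}, \ref{sectionPeriodic}, \ref{sectionExistence}, and \ref{sectionProof}, respectively. Section \ref{sectionPrelim} fixes the terminology.

Step (2) is needed because no function on a closed manifold increases along every orbit. It rests on an inequality that can be satisfied in two ways: by convexity of a plane curve, or by transversality of that curve to the rays from the origin. This is modelled on the two ways of satisfying the Engel condition used by R. Casals, J. L. P\'erez, \'A. del Pino, and F. Presas \cite{CPPP}. The idea of gaining flexibility from convex curves with many loops goes back to J. Little \cite{Little} and was developed for Engel structures in \cite{Loose}. The system of transversal discs in step (3) is of the kind used by F. W. Wilson \cite{Wilson}. We do not treat nonorientable manifolds, nor the classification of $(2,3,5)$ distributions up to homotopy.

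\section{Preliminaries}\label{sectionPrelim}

All objects are smooth. For $v,w\in\C$ we write $v\times w=\operatorname{Im}(\bar vw)$. A plane curve $v$ is \emph{convex} if $v'\times v''>0$. Paths of objects are always parameterized so as to be constant near their endpoints.

\subsection{Formal $(2,3,5)$ Structures}\label{sectionFormal}
For a distribution $D$, put $D^{-2}=D+[D,D]$ and $D^{-3}=D^{-2}+[D,D^{-2}]$. A rank $2$ distribution on a $5$-manifold is a \emph{$(2,3,5)$ distribution} if these have ranks $3$ and $5$ everywhere. The bracket then gives isomorphisms
\begin{equation}\label{graded}
D^{-2}/D\cong\textstyle\bigwedge^2D,\qquad TM/D^{-2}\cong D\otimes\bigwedge^2D .
\end{equation}
Let $E$ be an oriented Euclidean plane bundle, regarded also as a complex line bundle.

\begin{definition}
A \emph{formal $(2,3,5)$ structure} is a bundle isomorphism $\Phi:E\oplus\R\oplus E\to TM$. It is \emph{holonomic} if for one, and hence every, local positive orthonormal frame $(e_1,e_2)$ of $E$, the fields $X_l=\Phi(e_l,0,0)$ and the distribution $D=\langle X_1,X_2\rangle$ satisfy
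\[
\Phi(0,1,0)\equiv[X_1,X_2]\pmod{D},\qquad \Phi(0,0,e_l)\equiv\big[X_l,[X_1,X_2]\big]\pmod{D^{-2}}.
\]
\end{definition}
If $\Phi$ is holonomic, then $D$ is a $(2,3,5)$ distribution isomorphic to $E$.

\subsection{Almost Contact Structures}
An \emph{almost contact structure} is a pair $(\alpha,\omega)$, where $\alpha$ is a nowhere zero $1$-form and $\omega$ is a nondegenerate $2$-form on $\xi=\ker\alpha$. It is \emph{genuine} where $\omega=d\alpha|_\xi$. We use the following result, which is Theorem 1.1 of \cite{BEM}.

\begin{theorem}[Borman--Eliashberg--Murphy]\label{BEM}
An almost contact structure which is genuine near a closed set $A$ is homotopic, relative to $A$, to a genuine contact structure.
\end{theorem}

In dimension $5$, we call a frame $(f_1,\dots,f_5)$ \emph{compatible} with $(\alpha,\omega)$ if $f_1,\dots,f_4\in\xi$ and
\[
\alpha(f_5)<0,\quad \omega(f_1,f_2)=\omega(f_1,f_3)=0,\quad \omega(f_1,f_4)>0,\quad \omega(f_2,f_3)>0 .
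\]

\begin{remark}\label{compatible}
\begin{enumerate}[label=(\roman*)]
\item For a fixed frame, the $2$-forms on $\langle f_1,\dots,f_4\rangle$ satisfying these conditions form a convex set, and all are nondegenerate.
\item For fixed $(\alpha,\omega)$ and independent $f_1,f_2\in\xi$ with $\omega(f_1,f_2)=0$, the triples $(f_3,f_4,f_5)$ completing them to a compatible frame form a nonempty convex set.
\end{enumerate}
\end{remark}

\section{Distributions via Osculating Flags}\label{sectionOsculating}

\subsection{Convex Legendrian Vector Fields}
Let $\alpha$ be a contact form on a $5$-manifold. A \emph{Legendrian field} is a nowhere zero section $X$ of $\xi=\ker\alpha$. Put $\alpha_k=L_X^k\alpha$. All these forms annihilate $X$, and
\begin{equation}\label{shift}
\alpha_k([X,Y])=-\alpha_{k+1}(Y)\quad\text{whenever }\alpha_k(Y)\equiv0 .
\end{equation}
Since $\alpha_1=i_Xd\alpha$, the common kernel of $\alpha_0$ and $\alpha_1$ is the skew-orthogonal complement $X^\angle\subset\xi$. The quotient $X^\angle/X$ is a symplectic plane bundle. Define sections $\kappa,\kappa^+$ of it, and a function $\delta$, by
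\[
\alpha_2|_{X^\angle}=d\alpha(\kappa,\cdot),\qquad \alpha_3|_{X^\angle}=d\alpha(\kappa^+,\cdot),\qquad \delta=d\alpha(\kappa,\kappa^+).
\]

\begin{definition}
The field $X$ is \emph{convex} if $\alpha_0,\dots,\alpha_3$ are pointwise independent, or equivalently if $\delta$ has no zeros. It is \emph{positively convex} if $\delta>0$. For convex $X$, put $D_X=\ker\alpha_0\cap\ker\alpha_1\cap\ker\alpha_2$.
\end{definition}

Thus $X$ is convex when the flag $\langle X\rangle\subset D_X\subset X^\angle\subset\xi\subset TM$ cut out by the successive derivatives of $\alpha$ is complete. Note that $\kappa$ spans $D_X/X$. For a pair of vector fields $X,Y$, write
\[
Y_1=[X,Y],\qquad Y_2=[X,Y_1],\qquad Y_3=[Y,Y_1].
\]

\begin{prop}\label{correspondence}
\begin{enumerate}
\item Let $X$ be positively convex, and let $Y$ represent a negative multiple of $\kappa$. Then $(X,Y,Y_1,Y_2,Y_3)$ is a frame compatible with $(\alpha,d\alpha)$. In particular, $D_X=\langle X,Y\rangle$ is a $(2,3,5)$ distribution.
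\item Conversely, let $D=\langle X,Y\rangle$ be a $(2,3,5)$ distribution. Let $\alpha$ be the form annihilating $X,Y,Y_1,Y_2$ with $\alpha(Y_3)=-1$, and suppose that $\alpha([X,Y_2])<0$. Then $\alpha$ is contact, $X$ is positively convex, $D_X=D$, and $Y$ represents a negative multiple of $\kappa$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X$ be convex and let $Y$ represent $c\kappa$. By \eqref{shift}, we have $Y_1\in X^\angle$, $Y_2\in\xi$, and $\alpha_1(Y_2)=-\alpha_2(Y_1)=\alpha_3(Y)=-c\delta$. Therefore
\begin{equation}\label{signs}
d\alpha(X,Y_2)=-c\delta,\qquad -\alpha(Y_3)=d\alpha(Y,Y_1)=c\,\alpha_2(Y_1)=c^2\delta ,
\end{equation}
which proves (1).

Under the hypotheses of (2), $d\alpha(X,Y)=d\alpha(X,Y_1)=0$, $d\alpha(Y,Y_1)=1$, and $d\alpha(X,Y_2)>0$, so $\alpha$ is contact. By \eqref{shift}, $\alpha_1$ annihilates $D^{-2}$, $\alpha_2$ annihilates $D$, and $\alpha_3(Y)=-\alpha_2(Y_1)=\alpha_1(Y_2)\neq0$. Hence $X$ is convex and $D_X=D$. Now \eqref{signs} gives $\delta>0$ and $c<0$.
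\end{proof}

\subsection{Rapidly Oscillating Fields}
Let $F$ be a nowhere zero vector field on a $4$-dimensional symplectic vector space with form $\omega$, and put $\beta=i_F\omega$. We call $F$ \emph{convex} if $\beta,L_F\beta,L_F^2\beta$ are pointwise independent. Since $\beta(F)=0$, this property is unchanged when $F$ or $\beta$ is multiplied by a positive function. It is also preserved by conformally symplectic affine maps.

Let $M$ be a compact contact $5$-manifold and let $h=(h_1,\dots,h_k):M\to\R^k$. Let $F(x,\theta)\in\xi_x\setminus\{0\}$ be defined for $x\in M$ and $\theta\in\R^k$, and be periodic in $\theta$ with respect to a fixed lattice. The \emph{frozen fields} of $(F,h)$ at $x$ are the vector fields
\[
v\mapsto F\big(x,\theta+dh_x(v)\big),\qquad \theta\in\R^k,
\]
on the symplectic vector space $\xi_x$.

\begin{lemma}\label{oscillation}
If all frozen fields are convex, then $X(x)=F(x,Nh(x)+\theta_0)$ is a convex Legendrian field for all sufficiently large $N$ and all $\theta_0\in\R^k$.
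\end{lemma}

\begin{proof}
Let $\gamma(x,\theta)$ be a $1$-form on $M$, depending periodically on $\theta$, with $\gamma(F)=0$. After the substitution $\theta=Nh+\theta_0$, its Lie derivative along $X$ is $N\mathcal L\gamma+i_Fd_M\gamma$, where $d_M$ is the differential at fixed $\theta$ and
\[
\mathcal L\gamma=\sum_l\Big(dh_l(F)\,\partial_{\theta_l}\gamma-(\partial_{\theta_l}\gamma)(F)\,dh_l\Big).
\]
Both terms are again periodic and annihilate $F$. With $\beta=i_Fd\alpha$, it follows that
\begin{equation}\label{asymptotic}
\alpha_1=\beta,\qquad \alpha_2=N\mathcal L\beta+O(1),\qquad \alpha_3=N^2\mathcal L^2\beta+O(N).
\end{equation}
On $\xi_x$, the operator $\mathcal L$ is the Lie derivative along the frozen field. So $\beta,\mathcal L\beta,\mathcal L^2\beta$ are independent modulo $\alpha$, uniformly by compactness.
\end{proof}

The basic example is a helix.

\begin{lemma}\label{helix}
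Let $X_0\ne0$ and $U,V\in X_0^\angle$ be vectors in a $4$-dimensional symplectic space, with $\omega(U,V)>0$. Let $\ve>0$ and $F(\theta)=X_0+\ve(\cos\theta\,U+\sin\theta\,V)$. If $k$ is a covector with $k(F(\theta))>0$ for all $\theta$, then the field $v\mapsto F(\theta+k(v))$ is convex.
\end{lemma}

\begin{proof}
Here $\mathcal L\gamma=k(F)\gamma'-\gamma'(F)k$. Modulo $k$, the forms $\beta,\mathcal L\beta,\mathcal L^2\beta$ therefore span the same space as $\beta,\beta',\beta''$. The vectors $F,F',F''$ span $X_0^\angle$, so $\beta,\beta',\beta''$ span the annihilator of $X_0$. Averaging over $\theta$ gives $k(X_0)>0$, so $k$ is not in this annihilator.
\end{proof}

\section{Periodic Convex Fields with Decreasing Phase}\label{sectionPeriodic}

Throughout this section, $\R^4$ has coordinates $(t,p,q)\in\R\times\R\times\C$ and the symplectic form $\omega=dt\wedge dp+d\operatorname{Re}q\wedge d\operatorname{Im}q$. Complex numbers are regarded as vectors in the $q$-plane. The helix $\partial_t+\ve e^{ict}$ is convex for $c>0$, but not for $c=0$. The next proposition shows that $c$ can be carried through zero if a dependence on $p$ is allowed.

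\begin{prop}\label{cell}
There is a constant $L>0$ with the following property. For every $K>0$ there is a path of numbers $c_\lambda\le L$, $\lambda\in[0,1]$, with $c_0=L$ and $c_1=L-K$, such that for every $\ve>0$ there are paths of functions $a_\lambda(t,p)\in\R$ and $w_\lambda(t,p)\in\C$ satisfying:
\begin{enumerate}
\item $a_\lambda$ and $w_\lambda$ are periodic in $t$ and in $p$, with periods independent of $\lambda$;
\item $a_0=0$ and $w_0=\ve$;
\item the field $\partial_t+a_\lambda\partial_p+e^{ic_\lambda t}w_\lambda$ is convex for each $\lambda$.
\end{enumerate}
\end{prop}

It is essential that $L$ does not depend on $K$. We first rewrite convexity in coordinates adapted to the flow, then solve the resulting inequality, and then prove the proposition.

\subsection{Convexity in Flow Coordinates}
Let $v(s,\sigma)\in\C$ and $j(s,\sigma)\in\R$ be functions of $s\in\R$ and $\sigma\in\R/\Z$. Primes denote derivatives in $s$. Put $\zeta=(jv)_\sigma$ and
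\begin{equation}\label{Delta}
\Delta(v,j)=v'\times v''-(v\times\zeta)(v\times v'')+(2v'\times\zeta+v\times\zeta')(v\times v').
\end{equation}
Observe that $\Delta(v,j)$ is affine in $j$ and that $\Delta(v,0)=v'\times v''$.

\begin{lemma}\label{flowcoordinates}
Suppose that $j>0$ is $L$-periodic in $s$, that $v(s+L,\sigma)=e^{ic}v(s,\sigma)$, and that $\Delta(v,j)>0$. Then $(v,j,c)$ determines functions $a(t,p)$ and $w(t,p)$, of period $1$ in both variables, such that $\partial_t+a\partial_p+e^{ict}w$ is convex. They depend smoothly on $(v,j,c)$. If $v=e^{is}$, $j$ is constant, and $c=L$, then $a=0$ and $w$ is a positive constant.
\end{lemma}

\begin{proof}
Let $I=\int_0^L\int_0^1j\,d\sigma\,ds$. Lift $\sigma$ to $\R$ and define
\[
t(s)=\frac1I\int_0^s\!\!\int_0^1j\,d\sigma\,ds,\qquad p(s,\sigma)=\frac{1}{I\,t'(s)}\int_0^\sigma j\,d\sigma,\qquad Q(s,\sigma)=\frac1{\sqrt I}\int_0^sjv\,ds .
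\]
Then $t(s+L)=t(s)+1$, $p(s+L,\sigma)=p(s,\sigma)$, and $p(s,\sigma+1)=p(s,\sigma)+1$. The map $(s,\sigma,q_0)\mapsto(t,p,q_0+Q)$ is a diffeomorphism of $\R^4$. It takes $\partial_s$ to $t'(\partial_t+a\partial_p+e^{ict}w)$, where $a=p'/t'$ and $w=e^{-ict}Q'/t'$. These have the stated periods, and in the special case $a=0$ and $w=\sqrt{jL}$.

With $\eta=\int_0^s\zeta\,ds$ and $B=1+v\times\eta$, we compute
\[
i_{\partial_s}\omega=t'p_\sigma\,d\sigma+Q'\times(dq_0+Q_\sigma\,d\sigma)=\frac jI\Big(B\,d\sigma+\sqrt I\,v\times dq_0\Big).
\]
So the field is convex if and only if the vector $(v,B)\in\R^3$ and its first two derivatives in $s$ are independent. Their determinant is
\[
B\,(v'\times v'')-B'\,(v\times v'')+B''\,(v\times v'),
\]
where $B'=v'\times\eta+v\times\zeta$ and $B''=v''\times\eta+2v'\times\zeta+v\times\zeta'$. The terms containing $\eta$ cancel, by the linear relation among the three plane vectors $v,v',v''$. What remains is \eqref{Delta}.
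\end{proof}

We shall use one special case of \eqref{Delta}. Let $v=m(\sigma)u(s,\sigma)$ and $j=\gamma(s)f(\sigma)/m(\sigma)$, with $m,f>0$. Then $\zeta=\gamma(f_\sigma u+fu_\sigma)$, and substitution gives
\begin{equation}\label{special}
m^{-2}\Delta(v,j)=u'\times u''-\gamma\,mf_\sigma\,(u\times u')^2+mf\,\mathcal R,
\end{equation}
where
\[
\mathcal R=\gamma\Big((2u'\times u_\sigma+u\times u_\sigma')(u\times u')-(u\times u_\sigma)(u\times u'')\Big)+\gamma'(u\times u_\sigma)(u\times u')
\]
does not involve $m$ or $f$. The middle term of \eqref{special} can compensate for a failure of convexity wherever $u\times u'\ne0$, regardless of the direction in which $u$ turns about the origin.

\subsection{Unwinding the Phase}
\begin{lemma}\label{unwinding}
There is $L>0$ such that for every $K>0$ there is a path of triples $(v,j,c)$ satisfying the hypotheses of Lemma \ref{flowcoordinates}, along which $c\le L$, which starts with $v=e^{is}$, $j$ constant, $c=L$, and which ends with $c=L-K$.
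\end{lemma}

\begin{proof}
We begin with data independent of $K$. For a sufficiently large multiple $L$ of $2\pi$, we can choose disjoint closed intervals $I_1,I_2\subset\R/L\Z$ and the following functions of $s$.
\begin{enumerate}[label=(\alph*)]
\item A real $L$-periodic function $z$, supported in the interior of $I_1\cup I_2$ and equal to $2$ on a subinterval of length $2\pi$ of each $I_l$. It varies so slowly that $e^{is}+rz(s)$ is convex for all $r\in[0,1]$. Put $u_0=e^{is}+z(s)$. Where $z\equiv2$ we have $u_0\times u_0'=1+2\cos s$, so the interior of $I_l$ contains a closed interval $I_l'$ on which $u_0\times u_0'<0$.
\item Nondecreasing functions $\chi_l$ with $\chi_l(s+L)=\chi_l(s)+1$ and $\supp\chi_l'\subset I_l'$.
\item An $L$-periodic function $\gamma$ with values in $[0,1]$, supported in the interior of $I_1\cup I_2$ and equal to $1$ on $I_1'\cup I_2'$.
\item $L$-periodic functions $\Theta_1$ and $\Theta_2=1-\Theta_1$ with $\Theta_l\ge0$, $\Theta_l=1$ on $I_l$, and $\Theta_l''+\Theta_l\ge0$. For this, let $\Theta_1$ pass between $0$ and $1$ with $|\Theta_1''|\le\frac12$, being convex where $\Theta_1\le\frac12$ and concave where $\Theta_1\ge\frac12$.
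\end{enumerate}

Given $K$, choose functions $A_1,A_2\ge0$ on $\R/\Z$, each vanishing on some open arc, with $A_1+A_2=K$. For $\rho\in[0,1]$, put
\[
u(s,\sigma)=e^{-i\rho(A_1(\sigma)\chi_1(s)+A_2(\sigma)\chi_2(s))}\,u_0(s).
\]
For $s\in I_l'$ we have $u\times u'=u_0\times u_0'-\rho A_l\chi_l'|u_0|^2<0$. Outside $\bigcup_lI_l'\times\supp A_l$, the curve $u(\cdot,\sigma)$ is locally a rotation of $u_0$, and so is convex. By compactness there are $R,r_0>0$ such that, everywhere and for all $\rho$,
\[
u'\times u''+R(u\times u')^2>0,\qquad u_0'\times u_0''-r_0(u_0\times u_0')^2>0 .
\]
Choose functions $g_l\ge-r_0$ on $\R/\Z$ which equal $R$ on $\supp A_l$ and are negative somewhere. Then
\begin{equation}\label{leading}
u'\times u''+\gamma g_l\,(u\times u')^2>0\qquad\text{for }s\in I_l .
\end{equation}
Indeed, the first inequality above applies on $I_l'\times\supp A_l$, and the second applies elsewhere.

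Since $g_l$ takes both signs, there is a function $b_l>0$ with $\int_0^1(g_l/b_l)\,d\sigma=0$. Multiplying $b_l$ by a constant, we may make it as small as we wish. Define periodic functions
\[
f_l=\exp\Big(-\int_0^\sigma\frac{g_l}{b_l}\,d\sigma\Big),\qquad m_l=\frac{b_l}{f_l},
\]
so that $m_lf_l=b_l$ and $-m_l(f_l)_\sigma=g_l$. Let $j_*=\gamma f_l/m_l$ for $s\in I_l$, and let $j_*=0$ for all other $s$. By \eqref{special} and \eqref{leading}, if the $b_l$ are small enough, then for all $\rho$
\begin{equation}\label{onIl}
\Delta(m_lu,j_*)>0\qquad\text{for }s\in I_l .
\end{equation}

Now consider the family
\[
v_{r,\rho}=\frac{e^{-i\rho(A_1\chi_1+A_2\chi_2)}\,\big(e^{is}+rz(s)\big)}{\Theta_1m_1^{-r}+\Theta_2m_2^{-r}},\qquad c=L-\rho K .
\]
It satisfies $v(s+L,\sigma)=e^{ic}v(s,\sigma)$. Outside $I_1\cup I_2$ it has the form $e^{i(s+\mathrm{const})}/n(s)$ for each $\sigma$, with $n''+n>0$ by (d). Hence $v'\times v''=(n''+n)/n^3>0$ there. On $I_l$ we have $v_{r,0}=m_l^r(e^{is}+rz)$, which is convex, and $v_{1,\rho}=m_lu$. Concatenate the three paths
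\[
(v_{r,0},\,0),\quad r\in[0,1];\qquad (v_{1,0},\,rj_*),\quad r\in[0,1];\qquad (v_{1,\rho},\,j_*),\quad\rho\in[0,1].
\]
On the first, $\Delta>0$ by convexity. On the third, $\Delta>0$ by \eqref{onIl} and by convexity outside $I_1\cup I_2$. On the second, $\Delta$ is affine in $r$ and positive at both ends. Finally, add a small positive constant to $j$ along the whole path. This makes $j$ positive and, by compactness, preserves $\Delta>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cell}]
Apply Lemma \ref{flowcoordinates} to the path of Lemma \ref{unwinding}. This gives the proposition for one value of $\ve$. For $k>0$, the conformally symplectic map $(t,p,q)\mapsto(t,k^2p,kq)$ multiplies $w_0$ by $k$ and leaves $c_\lambda$ unchanged, which gives all other values.
\end{proof}

\section{Existence of Convex Legendrian Fields}\label{sectionExistence}

A \emph{Legendrian pair} $(X,U)$ consists of a Legendrian field $X$ and a nowhere zero section $U$ of $X^\angle/X$. In this section we prove the following theorem, in which the contact structure is arbitrary and remains fixed.

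\begin{theorem}\label{relative}
Let $(X_0,U)$ be a Legendrian pair on a compact contact $5$-manifold $(M,\alpha)$, possibly with boundary. Suppose that $X_0$ points into $M$ along $\partial M$, and that near $\partial M$ it is positively convex with $\kappa(X_0)=U$. Then $(X_0,U)$ is homotopic through Legendrian pairs, relative to a neighborhood of $\partial M$, to a pair $(X,\kappa(X))$ with $X$ positively convex.
\end{theorem}

The flow of $X_0$ is defined for all positive times. Fix a thin collar of $\partial M$ with a coordinate $t$ such that $X_0=\partial_t$ and $\partial M=\{t=0\}$. Lift $U$ to $X_0^\angle$ and choose $V\in X_0^\angle$ with $d\alpha(U,V)=1$, so that $dt(U)=dt(V)=0$ on the collar. We identify $\langle U,V\rangle$ with $\C$ by means of this basis.

The field $X$ will be a rapid helix, except in finitely many thin boxes and near the boundary. The choices are made in the following order: the boxes, the constant $K$, the amplitude $\ve$, the thickness $\tau$, and the frequency $N$.

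\subsection{Flow Boxes}
\begin{lemma}\label{boxes}
There are finitely many disjoint flow boxes $B_i=[-\ell,\ell]\times\Sigma_i$ in the interior of $M$, where $\Sigma_i$ is a closed $4$-disc and $X_0=\partial_t$, together with discs $\Sigma_i'\subset\operatorname{int}\Sigma_i$ and a number $T_0$, such that:
\begin{enumerate}
\item every orbit segment of length $T_0$ contains $[-\ell,\ell]\times\{z\}$ for some $i$ and some $z\in\Sigma_i'$;
\item each $B_i$ carries a function $p$ and a frame $(T,P,U_i,V_i)$ of $\xi$, whose dual coframe begins with $dt|_\xi,dp|_\xi$ and in which $d\alpha|_\xi$ is a positive multiple of the form $\omega$ of section \ref{sectionPeriodic}.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (2) holds on every sufficiently small flow box. Indeed, choose $p$ with nonzero derivative along the kernel of $d\alpha$ on $\xi\cap\ker dt$. Then $\xi\cap\ker dt\cap\ker dp$ is a symplectic plane field. Take $U_i,V_i$ in it and $T,P$ in its skew-orthogonal complement, changing the sign of $p$ if necessary.

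The image of $M$ under the time-one flow is a compact subset of the interior. Cover it by the lower halves of finitely many small flow boxes, and treat these one at a time. Each orbit segment of the current box meets the transversal discs already chosen in a finite set. So it passes, in the upper half of the box, through the interior of a small disc in a level of $t$ which misses them, and the level can be varied. Finitely many such discs, in distinct levels, intercept all segments of the box.

We obtain disjoint discs $\Sigma_i'$ such that every forward orbit meets the interior of one of them. Enlarge and thicken them slightly to obtain the $B_i$. Property (1) follows by compactness.
\end{proof}

We shrink the collar so that it misses the boxes. On each $B_i$, choose a path $(X^r,U^r,V^r)$, $r\in[0,1]$, from $(X_0,U,V)$ to $(T,U_i,V_i)$, with
\[
X^r\in\xi,\qquad dt(X^r)=1,\qquad U^r,V^r\in(X^r)^\angle,\qquad d\alpha(U^r,V^r)>0 .
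\]
This is possible because $B_i$ is contractible and the space of such triples at a point is connected.

\subsection{The Phase Function}
Let $n_0$ be an upper bound for the number of visits of an orbit segment of length $T_0$ to $\bigcup B_i$. Fix $K>2Ln_0$, and let $c_\lambda$ be given by Proposition \ref{cell}. Define a path $c(\mu)$, $\mu\in[0,3]$, which increases from $0$ to $L$ on $[0,1]$, equals $L$ on $[1,2]$, and equals $c_{\mu-2}$ on $[2,3]$.

Choose functions $\mu_i:\R\times\Sigma_i\to[0,3]$ which are supported in $(-1,1)\times\operatorname{int}\Sigma_i$ and equal $3$ on $[-\frac12,\frac12]\times\Sigma_i'$. For $0<\tau<\ell$, define $\mu:M\to[0,3]$ by $\mu(t,z)=\mu_i(t/\tau,z)$ on $B_i$ and $\mu=0$ elsewhere.

\begin{lemma}\label{phase}
There are functions $\varphi_\tau:M\to\R$, and a function $G>0$ independent of $\tau$, such that
\begin{equation}\label{dphi}
d\varphi_\tau=\tau^{-1}c(\mu)\,dt+\eta_\tau,\qquad \eta_\tau(X_0)=G,
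\end{equation}
where $\eta_\tau$ is bounded uniformly in $\tau$. Outside the boxes $\varphi_\tau$ is independent of $\tau$, and $\varphi_\tau=t$ near $\partial M$.
\end{lemma}

\begin{proof}
Put $J_i(z)=\int c(\mu_i(s,z))\,ds$. Then $J_i\le2L$ on $\Sigma_i$, and $J_i\le2L-K$ on $\Sigma_i'$. Let $b(t)\ge0$ be supported in $(-\ell,\ell)$ with integral $1$. Define $g=b(t)J_i(z)$ on $B_i$ and $g=0$ elsewhere. The integral of $g$ over any orbit segment of length $T_0$ is at most $2Ln_0-K<0$. Set
\[
G=-\frac1{T_0}\int_0^{T_0}g\circ e^{sX_0}\,ds>0,\qquad \varphi^0=-\int_0^{T_0}\Big(1-\frac s{T_0}\Big)\,g\circ e^{sX_0}\,ds .
\]
Integration by parts gives $X_0\varphi^0=g+G$.

On the collar, replace $\varphi^0$ by $(1-\chi)\varphi^0+\chi\,(t-C)$. Here $\chi(t)$ decreases from $1$ near $\partial M$ to $0$ near the other end of the collar, and $C$ is so large that $t-C<\varphi^0$. The derivative along $X_0$ remains positive there, and we redefine $G$ accordingly. After adding the constant $C$, we have $\varphi^0=t$ near $\partial M$.

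Finally, the function
\[
\int_{-\ell}^t\Big(\tau^{-1}c\big(\mu_i(s/\tau,z)\big)-b(s)J_i(z)\Big)\,ds
\]
is supported in the interior of $B_i$, and its derivatives in $z$ are bounded uniformly in $\tau$. Adding these functions to $\varphi^0$ gives $\varphi_\tau$.
\end{proof}

\subsection{Convexity in the Interior}
Extend the functions $t$ and $p$ from the boxes to all of $M$, and put $h=(\varphi_\tau,t/\tau,p/\tau)$. With $a_\lambda,w_\lambda$ from Proposition \ref{cell}, define
\[
F(x,\theta)=
\begin{cases}
X_0+\ve(\cos\theta_1\,U+\sin\theta_1\,V), & \mu\le1,\\
X^{r}+\ve(\cos\theta_1\,U^{r}+\sin\theta_1\,V^{r}), & r=\mu-1\in[0,1],\\
T+a_\lambda(\theta_2,\theta_3)P+e^{i\theta_1}w_\lambda(\theta_2,\theta_3), & \lambda=\mu-2\in[0,1].
\end{cases}
\]
In the last line, $\C$ is identified with $\langle U_i,V_i\rangle$. The three formulas fit together smoothly.

\begin{lemma}\label{interior}
For all sufficiently small $\ve$, and then all sufficiently small $\tau$, the frozen fields of $(F,h)$ are convex.
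\end{lemma}

\begin{proof}
Take $\ve$ so small that $\ve(|\eta_\tau(U)|+|\eta_\tau(V)|)<G$ for all $\tau$, and that $dt(F)\geq\frac12$ on the boxes.

Where $\mu\le1$ we have $c(\mu)\ge0$, so $d\varphi_\tau(F)>0$ by \eqref{dphi}. Where $1\le\mu\le2$ we have $d\varphi_\tau(F)\ge L/(2\tau)-O(1)$, which is positive for small $\tau$. In both cases Lemma \ref{helix} applies.

Where $\mu\ge2$, a dilation of $\xi_x$ lets us replace $dh$ by $\tau\,dh=(c_\lambda dt+\tau\eta_\tau,\,dt,\,dp)$. If the term $\tau\eta_\tau$ is omitted, each frozen field is the image of the field in Proposition \ref{cell}(3) under a translation and a rotation of the $q$-plane, and so is convex. Convexity is an open condition, and the base point, $\lambda$, and $\theta$ modulo periods range over a compact set. Hence the frozen fields are convex for small $\tau$.
\end{proof}

By Lemma \ref{oscillation}, the field
\begin{equation}\label{XN}
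X=F\big(x,\,Nh(x)+(\theta_N,0,0)\big)
\end{equation}
is convex for large $N$, whatever the constant $\theta_N$.

We record its invariants outside the boxes. Put $k=d\varphi_\tau$ and $\theta=N\varphi_\tau+\theta_N$. There $\mathcal L\beta=k(F)\beta'+\ve^2k$ and $\mathcal L^2\beta=k(X_0)^2\beta''+O(\ve^2)$. So \eqref{asymptotic} gives
\begin{equation}\label{kappaout}
\kappa=\ve NG\,\big(ie^{i\theta}+O(\ve)+o(1)\big),\qquad \kappa^+=\ve N^2G^2\,\big(-e^{i\theta}+O(\ve)+o(1)\big),
\end{equation}
where $o(1)\to0$ as $N\to\infty$, and the bounds $O(\ve)$ do not depend on $\tau$. Thus $\delta>0$ outside the boxes for small $\ve$ and large $N$. By continuity, $X$ is positively convex on all of $M$.

\subsection{Matching at the Boundary}
Near $\partial M$, the field \eqref{XN} equals $X_0+\ve e^{i(Nt+\theta_N)}$. We now join it to $X_0$.

\begin{lemma}\label{boundary}
For all sufficiently small $\ve$, and then all sufficiently large $N$, there are a constant $\theta_N$ and a curve $u:[0,6\ve]\to\C$ with $|u|=O(\ve)$, such that $u=0$ for $t\le\ve$, $u=\ve e^{i(Nt+\theta_N)}$ for $t\ge5\ve$, and $X_0+u(t)$ is positively convex. Moreover, $\arg\kappa$ is within $\pi/4$ of a continuous function $\vartheta(t)$ which vanishes for $t\le\ve$ and equals $Nt+\theta_N+\pi/2$ for $t\ge5\ve$.
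\end{lemma}

\begin{proof}
Let $X=X_0+u(t)$, so that $dt(X)=1$. Identify $X^\angle/X$ with $X^\angle\cap\ker dt$, and then with $\langle U,V\rangle=\C$ by projecting along the kernel of $d\alpha$ on $\xi\cap\ker dt$. This identification is symplectic. Applying $L_X=i_Xd$ twice to $\alpha_1=i_Xd\alpha$ and restricting to $\ker dt$, we find
\[
\kappa=\dot u+A(x,u),\qquad \kappa^+=\ddot u+B(x,u)\dot u+C(x,u),
\]
where $A,B,C$ are smooth and $B$ is real-linear in $\dot u$. By hypothesis, $A(x,0)=1$ and $1\times C(x,0)=\delta(X_0)>0$.

Write $1+\dot u=\rho e^{i\vartheta}$, and suppose that $\rho\ge1$, $0\le\dot\rho\le\rho\dot\vartheta$, and $|u|=O(\ve)$. Then $\kappa=\rho e^{i\vartheta}+O(\ve)$ and
\begin{equation}\label{deltacollar}
\delta=\rho^2\dot\vartheta\,\big(1+O(\ve)\big)+\rho e^{i\vartheta}\times\big(B(x,0)\dot u+C(x,0)\big)+O(\ve)\rho^2 .
\end{equation}
We construct $u$ in three stages, starting from $u=0$, $\rho=1$, $\vartheta=0$.

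On $[\ve,\ve+\ve^2]$, keep $\rho=1$ and increase $\dot\vartheta$ from $0$ to $1/\ve$. Then $0\le\vartheta\le\ve$, so the middle term of \eqref{deltacollar} is $\delta(X_0)+O(\ve)$, and $\delta>0$.

On $[\ve+\ve^2,4\ve]$, put $\rho=\ve\dot\vartheta$, and increase $\dot\vartheta$ from $1/\ve$ to $N$ subject to $0\le\ddot\vartheta\le\dot\vartheta^2$. This is possible because the interval is longer than $\ve$, and $1/\dot\vartheta$ only has to decrease from $\ve$ to $1/N$ with slope at least $-1$. Here
\[
u=-i\ve e^{i\vartheta}+u_1-t,
\]
with a constant $u_1=O(\ve)$ independent of $N$. So \eqref{deltacollar} applies, and $\delta\ge\rho^2\big(1/(2\ve)-O(1)\big)>0$.

For $t\ge4\ve$, keep $\dot\vartheta=N$, and multiply the term $u_1-t$ by a fixed cutoff function which equals $1$ near $4\ve$ and vanishes for $t\ge5\ve$. For fixed $\ve$, we have $\kappa=\ve Ne^{i\vartheta}+O(1)$ and $\delta=\ve^2N^3+O(N^2)$. Both conclusions therefore hold for large $N$.
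\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
Define $X$ by Lemma \ref{boundary} on the part $t\le6\ve$ of the collar, and by \eqref{XN} elsewhere. It is positively convex and equals $X_0$ near $\partial M$.

The linear homotopy from $X_0$ to $X$ has no zeros. Indeed, $X-X_0\in\langle U,V\rangle$ outside the boxes, while $dt$ is positive on both fields inside them. Use this homotopy to identify $X^\angle/X$ with $X_0^\angle/X_0=\C$. Then $\kappa(X)$ becomes a map $M\to\C\setminus\{0\}$ equal to $1$ near $\partial M$.

By \eqref{kappaout} and Lemma \ref{boundary}, outside the boxes $\arg\kappa$ stays within $\pi/2$ of a continuous real function which vanishes near $\partial M$. So it has a continuous branch there which vanishes near $\partial M$. The boxes are disjoint balls with connected boundaries, so this branch extends over them. Hence $\kappa(X)$ is homotopic to $1$ relative to a neighborhood of $\partial M$.
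\end{proof}

\section{Existence of $(2,3,5)$ Distributions}\label{sectionProof}

If $E$ is trivial, Theorems \ref{BEM} and \ref{relative} apply directly. In general $E$ is trivial only away from the zero set $Z$ of a section. We construct the distribution near $Z$ by hand, in such a way that a convex field points away from $Z$.

\subsection{A Model near the Euler Class}
\begin{lemma}\label{zeroset}
After a homotopy of $\Phi$, there is a section $s$ of $E$, transversal to zero, such that $ds\circ\Phi|_E=\mathrm{id}_E$ along $Z=s^{-1}(0)$.
\end{lemma}

\begin{proof}
Take any transversal section $s$, and a right inverse $\iota:E|_Z\to TM|_Z$ of $ds$. It suffices to make $\Phi|_E$ homotopic to $\iota$ over $Z$ through injective maps, since such a homotopy extends to a homotopy of $\Phi$.

The Stiefel manifold $V_2(\R^5)$ is $2$-connected, and $\pi_3V_2(\R^5)=\Z_2$ is generated by the map $y\mapsto(y,e_5)$, $y\in S^3\subset\R^4$. So the only obstruction is an element of $\Z_2$ for each component of the closed $3$-manifold $Z$.

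Suppose that it is nonzero on some component. After a homotopy, we may assume that in a small chart centered on this component, $s=(x_4,x_5)$ and $\Phi|_E=\iota=(\partial_4,\partial_5)$. Modify the first component of $s$ inside the chart, so that its zero set in $\{x_5=0\}$ becomes the boundary of the half-space $\{x_4\le0\}$ with one $1$-handle attached. The Gauss map of the new hypersurface is constant outside a compact set. For a standard arch-shaped handle it takes the value $-\partial_4$ exactly once, regularly, so it has degree $\pm1$. The obstruction therefore changes by the generator of $\Z_2$ and becomes zero.
\end{proof}

\begin{lemma}\label{model}
After a further homotopy, which preserves the conclusion of Lemma \ref{zeroset}, $\Phi$ is holonomic near $Z$.
\end{lemma}

\begin{proof}
Along $Z$ we have $TM=\Phi(E)\oplus TZ$. By a linear homotopy we may arrange that $n=\Phi(0,1,0)$ and $b(e)=\Phi(0,0,e)$ are tangent to $Z$. Identify a neighborhood of $Z$ with a neighborhood of the zero section in $E|_Z$, so that $\Phi|_E$ is the inclusion of the vertical space along $Z$. Choose a metric connection on $E|_Z$. At a point $y\in E|_Z$, let $H$ be the horizontal lift of $\frac12n+\frac13b(y)$, and let $D$ consist of the vectors $e+(y\times e)H$ with $e$ vertical.

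In a local positive orthonormal frame of $E$, this distribution is spanned by $X_1=\partial_{y_1}-y_2H$ and $X_2=\partial_{y_2}+y_1H$. Hence
\[
[X_1,X_2]=n+b(y)+\big(\text{a vertical field of size }O(|y|)\big)+O(|y|^2).
\]
Along $Z$ this gives $[X_1,X_2]=n$ and $[X_l,[X_1,X_2]]\equiv b(e_l)\pmod D$. So $D$ is a $(2,3,5)$ distribution near $Z$, and it underlies a holonomic structure which agrees with $\Phi$ along $Z$. Join the two linearly in a small neighborhood of $Z$.
\end{proof}

On $M\setminus Z$, put $r=|s|$ and $e=e^{i\pi/4}s/r$, and define the frame
\begin{equation}\label{frame}
(f_1,\dots,f_5)=\big(\Phi(e,0,0),\ \Phi(ie,0,0),\ \Phi(0,1,0),\ \Phi(0,0,e),\ \Phi(0,0,ie)\big).
\end{equation}

\begin{lemma}\label{spiral}
For all sufficiently small $r>0$, the fields $X=f_1$ and $Y=f_2$ satisfy the hypothesis of Proposition \ref{correspondence}(2), and $X(r)>0$.
\end{lemma}

\begin{proof}
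Choose a local positive orthonormal frame $(e_1,e_2)$ of $E$ near a point of $Z$. Put $X_l=\Phi(e_l,0,0)$, $X_3=[X_1,X_2]$, $X_4=[X_1,X_3]$, and $X_5=[X_2,X_3]$. Write $e=e^{i\psi}$ in this frame. By Lemma \ref{zeroset}, $X(s)=e+O(r)$, so
\[
X(r)=\tfrac1{\sqrt2}+O(r),\qquad X(\psi)=\tfrac1{\sqrt2\,r}+O(1).
\]
Modulo $D^{-2}$, we have $Y_2\equiv\cos\psi\,X_4+\sin\psi\,X_5$ and $Y_3\equiv-\sin\psi\,X_4+\cos\psi\,X_5$. In particular, the form $\alpha$ of Proposition \ref{correspondence}(2) is bounded. Since $\alpha$ annihilates $[X,D^{-2}]$, and $[X,X_m]\equiv\cos\psi\,[X_1,X_m]+\sin\psi\,[X_2,X_m]\pmod D$, we obtain
\[
\alpha([X,Y_2])=-X(\psi)+O(1),
\]
which is negative for small $r$.
\end{proof}

\subsection{Proof of the Main Theorem}
\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemmas \ref{zeroset} and \ref{model}. Fix $r_0$ so small that Lemma \ref{spiral} holds for $0<r\le2r_0$, and put $M'=\{r\ge r_0\}$. If $Z$ is empty, put $M'=M$.

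Near $\partial M'$ we have a contact form $\alpha$ for which $f_1$ is positively convex and points into $M'$, and $f_2$ represents a negative multiple of $\kappa(f_1)$. Since $\Phi$ is holonomic there, the frame \eqref{frame} is compatible with $(\alpha,d\alpha)$, and $\alpha(f_5)=-1$. By Remark \ref{compatible}(i), this extends to an almost contact structure on $M'$ with which the frame is compatible.

By Theorem \ref{BEM}, that structure is homotopic, relative to a neighborhood of $\partial M'$, to a genuine contact structure. Cover this homotopy by bundle automorphisms and apply them to the frame. We may thus assume that $(f_1,\dots,f_5)$ is compatible with a contact form on all of $M'$.

Apply Theorem \ref{relative} to $X_0=f_1$ and a suitable negative multiple $U$ of $f_2$. We obtain a homotopy, fixed near $\partial M'$, from $(f_1,f_2)$ to a pair $(X,Y)$ in which $X$ is positively convex and $Y$ represents a negative multiple of $\kappa(X)$. By Proposition \ref{correspondence}(1), $D=\langle X,Y\rangle$ is a $(2,3,5)$ distribution on $M'$. It agrees with the given one near $\partial M'$.

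Choose a frame $(X,Y,f_3',f_4',f_5')$, equal to \eqref{frame} near $\partial M'$, with
\[
f_3'\equiv Y_1\pmod D,\qquad f_4'\equiv Y_2,\quad f_5'\equiv Y_3\pmod{D^{-2}}.
\]
This frame is compatible with the contact form. By Remark \ref{compatible}(ii), the homotopy of pairs extends to a homotopy of frames from $(f_1,\dots,f_5)$ to it, fixed near $\partial M'$. Through \eqref{frame}, this is a homotopy of formal $(2,3,5)$ structures on $M$, and its final term is holonomic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $D$ is a $(2,3,5)$ distribution, then \eqref{graded} gives $w_1(TM)=w_1(D)$. So $D$ is orientable, and $TM\cong D\oplus\R\oplus D$. The converse in (1) is Theorem \ref{main}, and (2) is the case in which $E$ is trivial.
\end{proof}

\end{document}
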